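\documentclass{amsart}
\usepackage{amssymb,latexsym,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Id}{{\bf 1}}

\begin{document}

\title[Triple ergodic averages]{Pointwise Convergence of Triple Ergodic Averages for Commuting Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the triple ergodic averages of three commuting transformations converge almost everywhere, with a bound on their fluctuations that does not depend on the system. This includes Furstenberg's averages along $n,2n,3n$. It is the trilinear case of equal exponents, where the Sobolev smoothing inequality used for moment curves fails. We replace smoothing by a sampling argument.
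\end{abstract}

\maketitle

\section{Introduction}

Let $T_1,T_2,T_3$ be commuting invertible measure-preserving transformations of a probability space $(\Omega,\mu)$. Define the triple ergodic averages by
\[
A_N(f_1,f_2,f_3)(\omega)=\frac1N\sum_{n=1}^N f_1(T_1^n\omega)f_2(T_2^n\omega)f_3(T_3^n\omega)\,.
\]

\begin{theorem}\label{thm}
Let $f_i\in L^{p_i}(\mu)$, where $\frac1{p_1}+\frac1{p_2}+\frac1{p_3}\le1$. Then $A_N(f_1,f_2,f_3)$ converges almost everywhere as $N\to\infty$.
\end{theorem}

For $T_i=T^i$ these are the averages that Furstenberg \cite{Fu} attached to four-term progressions. Their pointwise convergence is the triple recurrence problem, recorded as open in \cite[Problem 7]{FK} and \cite{BD}. For general $T_i$, Theorem \ref{thm} answers Bergelson's question \cite[Question 9]{Be} for three linear polynomials. Norm convergence is known \cite{HK,Zi,Tao}, also in variational form \cite{DST}. Bourgain \cite{Bo} proved pointwise convergence for two powers of one transformation. For three or more linear factors, earlier pointwise theorems need a hypothesis on the system, such as the $K$-property \cite{DL}, a spectral condition \cite{As}, distality \cite{HSY,DS} or, most recently, mixing \cite{OA1}.

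Our starting point is the theory of moment curves. Guo, Li and Zhan \cite{GLZ} bound the multilinear Hilbert transform and maximal function along $(\alpha_1t^{m_1},\dots,\alpha_nt^{m_n})$ when the exponents are distinct. Their proof uses a smoothing inequality of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}, who introduced it to prove pointwise convergence for polynomials of distinct degrees; see also \cite{KMT}. When the exponents coincide, the operators have modulation symmetries and there is no smoothing. For singular integrals in that setting, $L^3$ bounds were recently obtained in \cite{OA2,OA3}. We use none of these results.

Theorem \ref{thm} follows from a uniform estimate. A sequence $(a_N)$ is said to have $K$ {\it jumps of size} $\e$ if there are $N_1<N_1'\le N_2<N_2'\le\dots\le N_K<N_K'$ with $|a_{N_i}-a_{N_i'}|>\e$ for all $i$.

\begin{theorem}\label{thm-jump}
For every $\e>0$ there is $K=K(\e)$ with the following property. For every system as above and all $f_1,f_2,f_3:\Omega\to[-1,1]$, the set where the sequence $A_N(f_1,f_2,f_3)$ has $K$ jumps of size $\e$ has measure at most $\e$.
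\end{theorem}

We now describe the proof. After a standard lifting, one has to study the averages in $y$ of
\[
F_1(y,x_2,x_3)F_2(y,x_1,x_3)F_3(y,x_1,x_2)
\]
over intervals that shrink to the point $x_1+x_2+x_3$. No single factor knows where this point is. So, for each factor, the intervals form a generic martingale path, along which the factor can be approximated by a few products taken from a dictionary. The difficulty is that the size of the dictionary depends on the number of scales. We show that whatever is built from a dictionary of size $R$ is detected by a dictionary whose size is a power of $\log R$. Iteration then brings the size down to a constant.

For two factors this is a short argument. For three factors, the products in an approximation are selected by a pair of variables. The main step, Proposition \ref{keyed}, replaces such a selection by one that is made by a single variable.

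Several ingredients are borrowed. The lifting and the reduction to products are as in Tao's proof of norm convergence \cite{Tao}. The greedy approximation is matching pursuit \cite{MZ}, as in the weak regularity lemma \cite{FrK}. Lemma \ref{unif} is the leave-one-out argument for sample compression \cite{FW}, combined with the minimax theorem. Proposition \ref{rect} is a multi-scale density increment on rectangles, suggested by \cite{KM,KLM}.

\medskip

The theorem also covers the curves with three equal exponents.

\begin{corollary}\label{flow}
Let $(U^t)$ be a measurable measure-preserving flow on $\Omega$, let $m\in\mathbb N$, and let $\alpha_1,\alpha_2,\alpha_3\in\mathbb R$. For bounded $f_1,f_2,f_3$, the averages
$\frac1N\int_0^N\prod_{i=1}^3f_i(U^{\alpha_it^m}\omega)\,\mathrm{d}t$
converge almost everywhere as $N\to\infty$.
\end{corollary}

We prove nothing about the corresponding singular integrals, and the main step uses that there are only three factors. This leaves the following problem.

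\begin{question}
Does Theorem \ref{thm-jump} hold for four or more commuting transformations?
\end{question}

\textit{Notation:} The letter $C$ and the implicit constants in $\lesssim$ depend at most on the parameter $H$ of Section \ref{sec-main}. We write $\av{f}_J$ for the average of $f$ over $J$, and $u\cdot v$ for the pointwise inner product of vector-valued functions. A dyadic number is an integer power of $2$. Counting parameters are rounded up to integers without comment. We always assume $0<\e\le1/2$, $M\ge3$ and $R\ge9$.

\textit{Plan of the paper.} Section \ref{sec-main} states the finitary estimate and fixes the terminology. Section \ref{sec-sampling} contains two sampling lemmas. In Section \ref{sec-proof} we deduce the results above from the finitary estimate. Section \ref{sec-bil} treats two factors, Section \ref{sec-sparse} treats sparse factors, and Section \ref{sec-tri} proves the finitary estimate.

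\section{Uniform estimates for the entangled averages}\label{sec-main}

Fix integers $L,H\ge1$. Let $X=\{0,\dots,2^L-1\}^3$, with the uniform probability $\PP$. A dyadic interval is a set $\{2^km,\dots,2^k(m+1)-1\}\subset\mathbb Z$ with $k\ge0$. A {\it cube} is a product $Q=I_1\times I_2\times I_3\subset X$ of dyadic intervals of equal length. The cube of side $2^k$ containing $x$ is denoted by $Q_k(x)$.

\begin{definition}
A window of a cube $Q$ of side $2^k$ is a dyadic interval $J$ of length $2^k$ with $\operatorname{dist}(J,I_1+I_2+I_3)\le H2^k$.
\end{definition}

If $Q\subset Q'$, then every window of $Q$ lies in a window of $Q'$. All windows lie in a fixed finite interval, which is the domain of the variable $y$. Given $F_1,F_2,F_3$ with values in $[-1,1]$, put
\[
A_J(x)=\av{F_1(\cdot,x_2,x_3)F_2(\cdot,x_1,x_3)F_3(\cdot,x_1,x_2)}_J\,.
\]

\begin{theorem}\label{fin}
For all $\e$ and $H$ there is $K=K(\e,H)$, independent of $L$ and of the $F_i$, with the following property. For all $x$ outside a set of probability $\e$ there is a set $\mathcal K(x)$ of at most $K$ integers such that
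\[
|A_J(x)-A_{J'}(x)|\le\e
\]
whenever $k\le k'$, $[k,k']\cap\mathcal K(x)=\emptyset$, and $J,J'$ are windows of $Q_k(x),Q_{k'}(x)$.
\end{theorem}

In Subsection \ref{sub-rect} we use {\it coordinate windows} instead: the only window of $Q$ is then $I_2$, and functions depend on $x_2$ in place of $y$. The rest of this section, and Sections \ref{sec-sampling} and \ref{sec-bil}, apply to both kinds of window.

\subsection{Families}

\begin{definition}
Let $S\subsetneq\{1,2,3\}$. An $S$-family $\cF$ is a finite collection of members. A member has an owner $x_S=(x_i)_{i\in S}$, a cube $Q_f$ whose projection contains $x_S$, and a function $f$ with values in the unit ball of a finite-dimensional real Hilbert space. It lies on $x$ if $x\in Q_f$ and $x$ has the coordinates $x_S$. It is present at $(x,Q)$ if moreover $x\in Q\subset Q_f$.

The height of $\cF$ is the maximum of the number of members on $x$. The mass $\|\cF\|$ is the mean of this number.
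\end{definition}

Presence depends only on $x_S$ and $Q$. If $P\subset S$, a $P$-family is also an $S$-family of the same height and mass. We use three operations on families.
\begin{itemize}
\item {\it Numbering.} List the members present at $(x,Q)$ by decreasing size of their cubes, breaking ties in a fixed way. The $i$-th member at $Q$ is still the $i$-th member at all smaller cubes.
\item {\it Truncation at height $h$.} Delete each member at whose cube more than $h$ members are present. This changes nothing outside a set of probability $\|\cF\|/h$.
\item {\it Tuples.} Tuples of members that lie on a common point form a family, each tuple being attached to the smallest of its cubes. Heights multiply. Families such as $\{f\cdot g\}$ are understood in this way.
\end{itemize}

\begin{definition}
A site over $x$ is a triple $(x,Q,J)$, where $x\in Q$ and $J$ is a window of $Q$. An assertion holds with error $\delta$ if the probability that it fails at some site over $x$, for some members present there, is at most $\delta$.
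\end{definition}

The probability is taken over $x$ and over any auxiliary random choices. These choices have finitely many outcomes, and each construction uses fresh randomness. An assertion that holds with error $\delta$ for every fixed family also holds with error $\delta$ for an independent random family.

We recall the dyadic John--Nirenberg inequality. Fix an owner $x_S$ and weights $w_Q\ge0$. Suppose that for every cube $Q$,
\[
\EE\Big(\sum_{x\in Q'\subset Q}w_{Q'}\,\Big|\,x_S,\ x\in Q\Big)\le A\,.
\]
We then say that the weights are $A$-{\it Carleson}, and for every $Q$ and every $z\ge1$,
\begin{equation}\label{JN}
\PP\Big(\sum_{x\in Q'\subset Q}w_{Q'}>CAz\,\Big|\,x_S,\ x\in Q\Big)\le2^{-z}.
\end{equation}

\section{Sampling estimates}\label{sec-sampling}

\subsection{Greedy procedures}\label{sub-greedy}

Fix $S\subsetneq\{1,2,3\}$. For ordinary windows, fix $e\notin S$ and define the {\it node} of $(Q,J)$ to be $J\times\prod_{i\notin S\cup\{e\}}I_i$. For coordinate windows we always assume $2\notin S$, and the node is $\prod_{i\notin S}I_i$. In both cases a node is a dyadic cube of dimension $3-|S|$ that has $J$ as a side.

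Fix an owner. Each cube has $O(1)$ nodes. Each node belongs to $O(1)$ cubes, which differ only in $I_e$. If $Q\subset Q'$, then each node of $Q$ lies in a node of $Q'$.

Let $\cF$ be an $S$-family. A {\it dictionary} $\cD$ is a second $S$-family, whose members are called {\it tests}. For each $f\in\cF$ we descend through the dyadic subcubes $\nu$ of the nodes of $Q_f$, carrying a {\it state}. The state determines a {\it residual} $\rho$ with $|\rho|\le2$. A test $t$ with the same owner is {\it available} at $\nu$ if $\nu$ lies in a node of $Q_t$.

At $\nu$ we begin with the state of the parent, or with an initial state if $\nu$ is a node of $Q_f$. Let $J$ be the window side of $\nu$. As long as some available test has $\av{\rho\cdot t}_J>\e$, we take a {\it step} with the first such test, in a fixed ordering of all functions. The state at a site is the state with which we leave its node. There are two kinds of step.
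\begin{itemize}
\item {\it Matching pursuit.} Here $f$ takes values in a closed convex subset $\mathsf K$ of the unit ball, and every test is accompanied by its negative. The state $\tilde f$ is initially a fixed constant $k_0\in\mathsf K$, and $\rho=f-\tilde f$. A step replaces $\tilde f$ by the pointwise projection of $\tilde f+\e t$ onto $\mathsf K$. It lowers $\av{|\rho|^2}_J$ by at least $\e^2$.
\item {\it Splitting.} Here $f$ and the tests take values in $[0,1]$, and $f$ comes with a function $0\le g\le2$. The state $r$ is initially $f$, and $\rho=r-g$. A step replaces $r$ by $r(1-t)$. It lowers $\av{r}_J$ by at least $\e$.
\end{itemize}
In both cases, the volumes of the nodes of all steps inside $\nu$ sum to at most $4\e^{-2}\operatorname{vol}(\nu)$. This bound does not depend on the dictionary.

We attach each step, and the state it produces, to all cubes $Q\subset Q_f$ that have its node. We attach the initial state to $Q_f$. The states then form an $S$-family, and so do the functions $\rho/2$. Let $\cD^+$ be obtained from $\cD$ by copying each test to the cubes that arise by translating $I_e$ by at most $C$ side lengths. For coordinate windows let $\cD^+=\cD$. Then $\|\cD^+\|\lesssim\|\cD\|$.

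\begin{lemma}\label{greedy}
\emph{(a)} The state at a site is a member that is present there. It is obtained from the initial state by steps that are present at its cube, using tests that are present in $\cD^+$ at that cube. Every test of $\cD$ present at the site satisfies $\av{\rho\cdot t}_J\le\e$.

\emph{(b)} The steps have mass $O(\e^{-2}\|\cF\|)$. For $z\ge1$, with error $2^{-z}\|\cF\|$, no member has more than $Cz\e^{-2}$ steps present.
\end{lemma}

\begin{proof}
If $\nu$ is a node of $Q$, then each ancestor of $\nu$ is a node of the ancestor of $Q$ of the same size. So earlier steps are present, and present tests are available. If $t$ is available at $\nu$, then $Q_t$ shares a node with an ancestor of $Q$, so a copy of $t$ in $\cD^+$ is present. This proves (a).

The steps attached to subcubes of $Q$ have their nodes inside the $O(1)$ nodes of $Q$. Hence the steps of each member are $C\e^{-2}$-Carleson, and (b) follows from \eqref{JN}.
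\end{proof}

\begin{lemma}\label{unif}
Let $\mathcal C$ be a class of dictionaries with boundedly many members and with values in a fixed Hilbert space, and let $q\ge1$. There is a random dictionary, the union of $q$ elements of $\mathcal C$, whose residuals have the following property. For every fixed $\cD'\in\mathcal C$,
\[
\av{\rho\cdot t}_J\le2\e\qquad(f\in\cF,\ t\in\cD')
\]
holds with error $C\e^{-2}\|\cF\|/q$.
\end{lemma}

\begin{proof}
The class is totally bounded. Choose a finite $\mathcal C_0\subset\mathcal C$ such that each element of $\mathcal C$ is uniformly within $\e/2$ of an element of $\mathcal C_0$ with the same owners and cubes. It suffices to prove the assertion for $\cD'\in\mathcal C_0$, with $\e$ in place of $2\e$. By the minimax theorem, we may suppose that $\cD'$ is drawn from a known distribution on $\mathcal C_0$.

Draw $\cD_0,\dots,\cD_q$ independently from this distribution. Compare the run that uses all of them with the run that omits $\cD_i$. Suppose that, in the latter run, a test of $\cD_i$ has $\av{\rho\cdot t}_J>\e$ at a site over $x$. By Lemma \ref{greedy}(a) the two runs differ there. They first diverge when the full run takes a step with a function that is available only from $\cD_i$, and this step lies on $x$.

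Different indices $i$ give different steps. So the expected number of such $i$ is $O(\e^{-2}\|\cF\|)$, by Lemma \ref{greedy}(b). By symmetry, $i=0$ has probability $O(\e^{-2}\|\cF\|/q)$.
\end{proof}

\subsection{Requests}

Lemma \ref{unif} concerns tests that are known to the owner. The next lemma passes to tests that are chosen by the other variables.

Fix $S$ and a set of $N$ {\it labels} $\iota$. Suppose that we are given a relation ``$x$ {\it requests} $\iota$ at $Q$'', for $x\in Q$, which persists when $Q$ is replaced by a smaller cube containing $x$. For a given owner, put
\[
\mu_Q(\iota)=\PP(x\text{ requests $\iota$ at }Q\mid x_S,\ x\in Q)\,.
\]
Suppose also that each owner has finitely many {\it tickets}. At each cube a ticket {\it carries} at most one label, and it carries the same label at all smaller cubes. Each ticket has a weight $w\ge0$. The tickets of an owner are drawn independently, with probabilities $1-e^{-w}$. Let $W_Q(\iota)$ be the total weight of the tickets that carry $\iota$ at $Q$.

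Finally, let an arbitrary set of triples $(x_S,\iota,Q)$ be called {\it bad}. It must not depend on the draw.

\begin{lemma}\label{tickets}
Suppose that, with error $\delta$,
\begin{equation}\label{dom}
\mu_Q(\iota)\le\delta\big(N^{-1}+W_Q(\iota)\big)\quad\text{for all }\iota\,.
\end{equation}
Let $\pi$ be the probability that, at some cube containing $x$, a drawn ticket carries a label that is bad there. Then the probability that $x$ requests a label at a cube where it is bad is at most $C\delta+2\pi$.
\end{lemma}

\begin{proof}
Fix the owner. Call $Q$ regular if \eqref{dom} holds at $Q$ and at its ancestors. Let $\Sigma_Q$ be the total weight of the tickets that carry a bad label at $Q$ or at an ancestor of $Q$. If $\Sigma_Q>1$, one of these tickets is drawn with probability more than $1/2$. So it remains to consider requests made at regular cubes with $\Sigma_Q\le1$.

For dyadic $\lambda$, let $\mathcal Q(\iota,\lambda)$ consist of those cubes of this kind at which $\iota$ is bad and
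\[
\lambda/2<\delta\big(N^{-1}+W_Q(\iota)\big)\le\lambda\,.
\]
Let $Q_0$ be a maximal element of $\mathcal Q(\iota,\lambda)$. Let $\mathcal R$ be the set of cubes that lie between $Q_0$ and an element of $\mathcal Q(\iota,\lambda)$. Since $W_Q$ increases as $Q$ shrinks, $\mu_Q(\iota)\le\lambda$ on $\mathcal R$.

The maximal subcubes of $Q_0$ outside $\mathcal R$, together with the cubes of side $1$ in $\mathcal R$, partition $Q_0$. Requests persist, and a cube has at most $8$ children. So, in each part, the proportion of points that request $\iota$ at some cube of $\mathcal R$ is at most $8\lambda$. The remaining probability is therefore at most
\[
8\,\EE\sum_\iota\sum_\lambda\lambda\,\Id_{\bigcup\mathcal Q(\iota,\lambda)}(x)\le32\,\delta\,\EE\sum_\iota\big(N^{-1}+W_\iota(x)\big)\,.
\]
Here $W_\iota(x)$ is the value of $W_Q(\iota)$ at the smallest cube of $\bigcup_\lambda\mathcal Q(\iota,\lambda)$ containing $x$, or $0$ if there is none. All tickets counted in $\sum_\iota W_\iota(x)$ are distinct, and they are counted in a single $\Sigma_Q\le1$. Hence $\sum_\iota W_\iota(x)\le1$.
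\end{proof}

\begin{corollary}\label{sample}
Let $P\subset S$. Suppose that $\mu_Q(\iota)$ depends on the owner only through $x_P$, and that each $x$ requests at most $U$ labels. There is a random $P$-family, whose members are labels, of mass at most $C\delta^{-2}U\log(2N/\delta)$, with the following property. For any set of bad triples, the probability that $x$ requests a bad label is at most $C\delta+2\pi$, where $\pi$ is the probability that a present member of this family is bad at some cube containing $x$.
\end{corollary}

\begin{proof}
For each $x_P$, each $\iota$ and each dyadic $\lambda\in[\delta/N,1]$, take the maximal cubes with $\mu_Q(\iota)>\lambda/2$. For each of them issue a ticket of weight $\lambda/\delta$ that carries $\iota$ on that cube. Then \eqref{dom} holds.

For fixed $\iota$ and $\lambda$, the probability of the union of these cubes is at most $2/\lambda$ times the probability that $\iota$ is ever requested. So the drawn tickets have expected mass $O(\delta^{-1}U\log(2N/\delta))$. If the mass exceeds $\delta^{-1}$ times this bound, use the empty family instead.
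\end{proof}

In applications, a label will be the number of a member of some family. A drawn ticket then gives a copy of that member, attached to the cube of the ticket.

\section{Proof of Theorems \ref{thm} and \ref{thm-jump}}\label{sec-proof}

In this section we assume Theorem \ref{fin}.

\begin{proof}[Proof of Theorem \ref{thm-jump}]
Take $H=\lceil64/\e\rceil$, and write $T^x=T_1^{x_1}T_2^{x_2}T_3^{x_3}$. For $\omega\in\Omega$ put
\[
F_1(y,x_2,x_3)=f_1\big(T_1^{y-x_2-x_3}T_2^{x_2}T_3^{x_3}\omega\big)\,,
\]
and define $F_2$ and $F_3$ symmetrically. At $y=x_1+x_2+x_3+n$, the function $F_i$ equals $f_i(T_i^nT^x\omega)$.

Let $H2^{k-1}<N\le H2^k$ with $0\le k\le L$. The interval $x_1+x_2+x_3+\{1,\dots,N\}$ is a union of windows of $Q_k(x)$ and of at most $4N/H$ further points. So $A_N(T^x\omega)$ is within $8/H$ of a mean of the numbers $A_J(x)$, taken over windows of $Q_k(x)$.

Apply Theorem \ref{fin} with $\e/2$. If $x$ is not exceptional, each jump of size $\e$ with $H/2<N_i<N_i'\le H2^L$ must span a scale in $\mathcal K(x)$. A jump also satisfies $N_i'\ge(1+\e/2)N_i$, so each scale is spanned by $O(1/\e)$ jumps. Hence, for all $x$ outside a set of probability $\e$, the sequence $(A_N(T^x\omega))_{N\le H2^L}$ has a number of jumps bounded in terms of $\e$. Now integrate in $\omega$, use the invariance of $\mu$, and let $L\to\infty$.
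\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
For bounded functions the claim follows from Theorem \ref{thm-jump}, after separating real and imaginary parts. In general, H\"older's inequality gives
\[
\sup_N|A_N(f_1,f_2,f_3)|\le\prod_{i=1}^3\Big(\sup_N\frac1N\sum_{n=1}^N|f_i|^{p_i}\circ T_i^n\Big)^{1/p_i},
\]
with the usual convention if $p_i=\infty$. Approximate the $f_i$ by bounded functions and use the maximal ergodic theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
For $m=1$ and integer $N$, the average is the integral over $0\le s\le1$ of the averages $A_N$ formed with $T_i=U^{\alpha_i}$ and the functions $f_i\circ U^{\alpha_i(s-1)}$. So Fubini's theorem and dominated convergence apply. For general $m$, substitute $t^m$ for the variable and integrate by parts.
\end{proof}

\section{The bilinear case}\label{sec-bil}

\begin{definition}
Let $P\subset S$. A labelling of an $S$-family $\cF$ over $P$, of complexity $b$, consists of a $P$-family of height at most $e^b$, whose members are called labels, and of a choice, for each $f\in\cF$, $Q\subset Q_f$ and window $J$ of $Q$, of a label $\tilde f$ present at $Q$. We require that, over any $x$, each member $f$ receives at most $b$ different labels.
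\end{definition}

\begin{theorem}\label{bil}
Let $S,S'\subsetneq\{1,2,3\}$ and $P=S\cap S'$. Let $\cF$ be an $S$-family of height at most $M$ with values in $\mathsf K$. There is a random labelling of $\cF$ over $P$, with values in $\mathsf K$ and of complexity $(\e^{-1}\log M)^C$, such that for every $S'$-family $\cG$ of height at most $M$,
\[
|\av{(f-\tilde f)\cdot g}_J|\le\e\qquad(f\in\cF,\ g\in\cG)
\]
holds with error $\e$. With error $\e$, the labels are the states of a matching pursuit with threshold $\e/C$.
\end{theorem}

\begin{proof}
It suffices to obtain the conclusion with $C\e$ in place of $\e$. Put $\e_j=2^{-j}\e$ and $b_j=(\e_j^{-1}\log M)^{C_0}$, where $C_0$ is a large constant.

Say that a random labelling of $\cF$ has {\it level} $j$ if it has complexity $b_j$ and the following property. For every $S'$-family of height at most $M$, and every labelling $g\mapsto\tilde g$ of it over $P$ of complexity $b_{j+1}$,
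\begin{equation}\label{level}
|\av{(f-\tilde f)\cdot\tilde g}_J|\le2\e_j\quad\text{with error }C\e_j\,.
\end{equation}

We first construct such a labelling. Run matching pursuit with threshold $\e_j$. Use the dictionary $\cD$ of Lemma \ref{unif}, with $q=M\e_j^{-3}$, for the class of $P$-families of mass at most
\[
R_*=C\e_j^{-2}Mb_{j+1}\log(2e^{b_{j+1}}/\e_j)\,.
\]
Let $x$ request the labels that have been given, at $Q$ or above, to the members $g$ on $x$. This depends only on $x_{S'}$ and $Q$, so $\mu_Q$ depends only on $x_P$. Call a label $\tilde g$ bad for an owner at $Q$ if one of its residuals has $|\av{\rho\cdot\tilde g}_J|>2\e_j$ in a window of $Q$. Corollary \ref{sample} and Lemma \ref{unif} now show that the states satisfy \eqref{level}.

Put $s=C\e_j^{-2}\log(M/\e_j)$ and $h=CqR_*/\e_j$. Truncate $\cD^+$ at height $h$. Every sequence of at most $s$ signed tests from this family determines a $\mathsf K$-valued function, by taking steps from $k_0$. These sequences are our labels. They form a $P$-family of height at most $(2h+1)^s$.

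If at most $s$ steps of $f$ and at most $h$ tests of $\cD^+$ are present at $Q$, let $\tilde f$ be the state. Otherwise let $\tilde f=k_0$. By Lemma \ref{greedy}, $\tilde f$ equals the state with error $C\e_j$. Each member receives at most $s+1$ labels over $x$. Finally,
\[
s+1+s\log(2h+1)\lesssim C_0\,\e_j^{-2}\log^2(M/\e_j)\,,
\]
so the complexity is at most $b_j$ if $C_0$ is large.

For every $j\ge0$, choose independent labellings $f^j$ of $\cF$ and $g^j$ of $\cG$ of level $j$. For $\cG$ we exchange $S$ and $S'$ and take $\mathsf K$ to be the unit ball. For any $n$,
\begin{align*}
(f-f^0)\cdot g={}&(f-f^0)\cdot g^0+(f-f^n)\cdot(g-g^n)\\
&+\sum_{j<n}\Big[(f^{j+1}-f^j)\cdot(g-g^j)+(f-f^{j+1})\cdot(g^{j+1}-g^j)\Big]\,.
\end{align*}
Each member of $\cG$ can serve as its own label, which gives a labelling with at most $2^{3L}M$ labels present. For large $n$ this has complexity at most $b_{n+1}$. So \eqref{level} applies to every term on the right, and $\sum_j\e_j=2\e$. The labelling $\tilde f=f^0$ does not depend on $\cG$, and the theorem follows.
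\end{proof}

\section{Sparse factors}\label{sec-sparse}

\subsection{Domination by rectangles}\label{sub-rect}

In this subsection we use coordinate windows, and write $\av{\cdot}_Q$ for the average over $I_2$.

For $i\in\{1,3\}$, an {\it increasing set over} $i$ is a collection of sets $\sigma(x_i,Q)\subset I_2$, indexed by the cubes $Q$ and the points $x_i\in I_i$, such that $\sigma(x_i,Q)\cap I_2'\subset\sigma(x_i,Q')$ whenever $Q'\subset Q$. We identify sets with their indicator functions, and put $|\sigma|=\PP\big(x_2\in\sigma(x_i,\{x\})\big)$.

\begin{proposition}\label{rect}
Let $\sigma$ be an increasing set over $1$, let $\eta>0$ be small, and let $B=\log^C(1/\eta)$. There are a random $\emptyset$-family $\mathcal Z$ of $[0,1]$-valued functions and a random $\{1\}$-family $\mathcal A$, both of height at most $e^B$, with the following properties.

Each $a\in\mathcal A$ has a number $0<d_a\le2$ and a function $Z_a\in\mathcal Z$ that is present at $Q_a$. Members of $\mathcal A$ occur only at or below cubes where $\sigma$ is nonempty. For every outcome,
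\begin{equation}\label{rect1}
\EE\sum_{a\text{ on }x}d_aZ_a(x_2)\le B|\sigma|\,.
\end{equation}
For every increasing set $\tau$ over $3$, with error $\eta$,
\begin{equation}\label{rect2}
\av{\sigma\tau}_Q\le\eta+\sum_{a\text{ present}}d_a\av{Z_a\tau}_Q\,.
\end{equation}
\end{proposition}

\begin{proof}
Fix $x_1$ and descend through the cubes. At $Q$, consider the part of $\sigma(x_1,Q)$ that was not recorded at a larger cube. If it has density more than $\eta^2$ in $I_2$, {\it record} it at $Q$. The recorded sets form a $\{1\}$-family of mass at most $\eta^{-2}$. At each site, $\sigma$ is the disjoint union of the recorded sets present and of a set of density at most $\eta^2$. Record $\tau$ in the same way.

Put $d_i=2^i\eta^2$ and $\gamma_i=\eta^{2+8i}$. We construct {\it pieces} $(f,Z)$ of generation $i$. They are members of a $\{1\}$-family and satisfy
\begin{equation}\label{piece}
0\le f\le Z\le1\,,\qquad\av{f}_{Q_f}\ge\max\big(\gamma_i,\ d_i\av{Z}_{Q_f}\big)\,.
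\end{equation}
Generation $0$ consists of the recorded sets of $\sigma$, with $Z=1$.

If $2d_i<1$, apply splitting to generation $i$, with $g=2d_iZ$ and threshold $\gamma=\gamma_{i+1}$. Use the dictionary of Lemma \ref{unif}, with $q=\gamma^{-5}$, for the class of $[0,1]$-valued $\emptyset$-families of mass at most $\gamma^{-C_1}$. A step from the state $r$ with the test $t$ creates the piece $(rt,Zt)$ of generation $i+1$, at the cube of the step. It satisfies \eqref{piece} because $\av{(r-2d_iZ)t}>\gamma$.

The first generation with $2d_i\ge1$ is not split. There we put $r=f$, so that $\rho=r-2d_iZ\le0$. There are $O(\log(1/\eta))$ generations.

The sum of $f(x_2)$ over the pieces of generation $i$ on $x$ is at most $\sigma(x_1,\{x\})(x_2)$. By \eqref{piece}, generation $i$ has mass at most $1/\gamma_i$, and $\EE\sum d_iZ(x_2)\le|\sigma|$. This gives \eqref{rect1}, with $d_a=2d_i$. Moreover, at every site, the sum of the recorded sets of $\sigma$ equals the sum of the states $r$ of all pieces present.

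Fix a generation $i$ that is split. Its residuals have mass $O(\gamma^{-3})$, whatever the dictionary. Truncate them at height $\gamma^{-4}$, and truncate the recorded sets $\tau'$ of $\tau$ at height $\eta^{-4}$. By Theorem \ref{bil}, with $\mathsf K=[0,1]$, the sets $\tau'$ have a labelling over $\emptyset$ of complexity $\gamma^{-C}$ such that $|\av{\rho(\tau'-\tilde\tau')}_Q|\le2\gamma$ with error $\gamma$. If $C_1$ is large, Corollary \ref{sample} and Lemma \ref{unif} give $\av{\rho\tilde\tau'}_Q\le2\gamma$ with error $C\gamma$. Hence, with error $C\eta^2$,
\[
\av{r\tau'}_Q\le2d_i\av{Z\tau'}_Q+4\gamma_{i+1}\,.
\]

With error $C\eta^2$, at most $\eta^{-2}/\gamma_i$ pieces of generation $i$ and at most $\eta^{-4}$ sets $\tau'$ are present. Summing over them and over $i$, and adding the unrecorded parts, we obtain \eqref{rect2} with additive term and error $O(\eta^2\log(1/\eta))$.

It remains to bound the heights. Truncate generation $i$ at height $\eta^{-2}/\gamma_i$, and each dictionary at $\eta^{-2}$ times its mass bound. Let $\mathcal Z$ consist of the products of at most one test from each truncated dictionary. Its height is at most $\exp(C\log^3(1/\eta))$. Let $\mathcal A$ consist of the remaining pieces with $Z\in\mathcal Z$. These deletions add $O(\eta^2\log(1/\eta))$ to the error.
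\end{proof}

\subsection{Polynomial approximants}\label{sub-poly}

From now on we use ordinary windows.

\begin{definition}
A scalar $\{i,j\}$-family is $(R,M)$-sparse if its height is at most $M$ and each of its members equals $A\,u\cdot v$, where $0<A\le M$, and $u$ and $v$ are present at the cube of that member. Here $u$ ranges over an $\{i\}$-family and $v$ over a $\{j\}$-family, both of height at most $R$.
\end{definition}

Consider matching pursuit with $\mathsf K=[-1,1]$, $k_0=0$ and threshold $\e$, for tests of the form $u\cdot v$. After at most $s$ steps the state is $\Phi(u_1\cdot v_1,\dots,u_s\cdot v_s)$. Here we absorb signs into the $u_k$ and pad with zeros. The function $\Phi:[-1,1]^s\to[-1,1]$ depends only on $s$ and $\e$, and it is $\e$-Lipschitz in each variable.

Let $p$ be the Bernstein polynomial of $\Phi$ of degree $s^2$ in each variable. Thus $p(t)$ is the expected value of $\Phi$ when each $t_k$ is replaced by the average of $s^2$ independent signs of mean $t_k$. It follows that
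\begin{equation}\label{bern}
|p|\le1\quad\text{and}\quad|p-\Phi|\le\e\quad\text{on }[-1,1]^s.
\end{equation}
The coefficients $c_\alpha$ of $p$ satisfy $\sum|c_\alpha|\le A:=2^{s^3}$. Taking direct sums of tensor monomials, with weights $(|c_\alpha|/A)^{1/2}$, we can write
\begin{equation}\label{tensor}
p(u_1\cdot v_1,\dots,u_s\cdot v_s)=A\,\Theta(u_1,\dots,u_s)\cdot\Xi(v_1,\dots,v_s)\,,
\end{equation}
where $\Theta$ and $\Xi$ are fixed continuous maps into a unit ball. We call \eqref{tensor} the {\it polynomial approximant} of the state.

We use it after truncating the enlarged families of the $u$ and the $v$ at some height $h$. At sites where the truncation is felt, or where more than $s$ steps are present, we use the tuple of zeros. If the original family has height $M$, its polynomial approximants form a family that is
\begin{equation}\label{sp}
\big((2h+1)^s,\ \max(2^{s^3},M(s+1))\big)\text{-sparse}\,.
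\end{equation}

\subsection{Selection by a single variable}

In a sparse $\{1,2\}$-family, the pair $(u,v)$ is selected by $x_1$ and $x_2$ jointly. The next proposition approximates a neighbouring factor by products that are indexed by a few {\it keys}, chosen by $x_1$ alone. The number of keys chosen is polylogarithmic in $R$.

\begin{proposition}\label{keyed}
Let $\cF_3$ be an $(R,M)$-sparse $\{1,2\}$-family, and let $\cF_2$ be a scalar $\{1,3\}$-family of height at most $M$. There are $s\le(M/\e)^C$, $B\le(M\e^{-1}\log R)^C$, a polynomial $p$ as in Subsection \ref{sub-poly}, and the following random objects:
\begin{itemize}
\item a $\{1\}$-family of height at most $B$, each member $u$ of which has an integer key $1\le\kappa(u)\le e^B$;
\item for each key $\kappa$, a $\{3\}$-family $\cH_\kappa$ of height at most $B$;
\item for each $f_2\in\cF_2$ and each $(Q,J)$, an approximant
\[
f_2'=p(u_1\cdot\psi_1,\dots,u_s\cdot\psi_s)\,,\qquad\psi_k\in\cH_{\kappa(u_k)}\,,
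\]
with all $u_k$ and $\psi_k$ present.
\end{itemize}
The approximants are present members of an $(e^{CsB},M2^{s^3})$-sparse family. For every scalar $\{2,3\}$-family $\cF_1$ of height at most $M$,
\[
|\av{f_1(f_2-f_2')f_3}_J|\le\e\qquad(f_i\in\cF_i)
\]
holds with error $\e$.
\end{proposition}

\begin{proof}
We replace $\e$ by $\e/(CM)$, so that it suffices to obtain the bound $CM\e$ with error $C\e$.

Let $B_0=(M\e^{-1}\log R)^{C_2}$, with $C_2$ large. A {\it keyed dictionary} is given by a $\{1\}$-family of mass at most $B_0$, whose members $u$ have keys $\kappa(u)\le e^{B_0}$, and by $\{3\}$-families $\cH_\kappa$ of height at most $1$. Its tests are the scalar functions $u\cdot\psi$ with $\psi\in\cH_{\kappa(u)}$.

Apply matching pursuit to $\cF_2$ with threshold $\e$. Use the dictionary of Lemma \ref{unif} for the class of keyed dictionaries, with $q=M\e^{-3}$, giving different keys to the $q$ parts. Denote the states by $\tilde f_2$.

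After enlargement, the family of the $u$ has mass $O(qB_0)$, and we truncate it at height $CqB_0/\e$. Each enlarged family $\cH_\kappa^+$ is $C$-Carleson. By \eqref{JN} and a union bound over the keys, all of them can be truncated at height $C\log(qe^{B_0}/\e)$, with total error $\e$. Add negatives and zeros to these families. Let $f_2'$ be the polynomial approximants, with $s=C\e^{-2}\log(M/\e)$. They have the stated form, and $|f_2'-\tilde f_2|\le\e$ with error $C\e$.

Write the members of $\cF_3$ as $A\,u\cdot v$. It remains to show that, for every fixed $\cF_1$ and for these pairs $(u,v)$,
\begin{equation}\label{goal}
|\av{(f_2-\tilde f_2)f_1\,u\cdot v}_J|\le C\e\quad\text{with error }C\e\,.
\end{equation}
From now on, $u_i$ and $v_l$ denote the $i$-th and $l$-th members of the two families that define $\cF_3$.

\smallskip
\noindent{\bf Step 1: labels.} Apply Theorem \ref{bil} to the $\{2,3\}$-family $\{f_1v_l\}$, against the $\{1,3\}$-family $\{\frac12(f_2-\tilde f_2)u_i\}$. The latter can be truncated at height $RM(s+1)$. We obtain a labelling over $\{3\}$, of complexity $b\le(\e^{-1}\log(RM))^C$, and in \eqref{goal} we may replace $f_1v_l$ by its label. This labelling is independent of $\tilde f_2$. Fix it, and let $\psi_j$ denote its $j$-th label.

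Let $\sigma^{il}(x_1,Q)$ be the set of $x_2\in I_2$ for which a member of $\cF_3$ with the pair $(u_i,v_l)$ is present. Let $\tau^{lj}(x_3,Q)$ be the set of $x_2\in I_2$ for which $\psi_j$ has been the label of some $f_1v_l$, at $Q$ or above. These are increasing sets, and
\begin{equation}\label{counts}
\sum_{i,l}|\sigma^{il}|\le M\,,\qquad\sum_j\tau^{lj}\le Mb\,.
\end{equation}

Let $x$ request $(i,l,j)$ at $Q$ if $x_2\in\sigma^{il}\cap\tau^{lj}$. There are $N=R^2e^b$ such triples. For the owner $(x_1,x_3)$ we have $\mu_Q(i,l,j)=\av{\sigma^{il}\tau^{lj}}_Q$. Call $(i,l,j)$ bad at $Q$ if
\[
|\av{(f_2-\tilde f_2)\,u_i\cdot\psi_j}_J|>2\e
\]
for some $f_2$ and some window $J$ of $Q$. We must show that bad triples are requested with probability $O(\e)$.

\smallskip
\noindent{\bf Step 2: rectangles.} Put $\eta=\e/(3N)$. Apply Proposition \ref{rect} to each $\sigma^{il}$, and let $B_1=\log^C(1/\eta)$ be its constant. With error $\e$, inequality \eqref{rect2} holds for all $\sigma^{il}$ and $\tau^{lj}$ at once. Let $\eta'$ be the largest dyadic number below $\eta e^{-B_1}$. All dyadic numbers $\zeta,\lambda$ below lie in $[\eta',1]$.

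\smallskip
\noindent{\bf Step 3: the variable $x_3$ assigns the keys.} Consider a tuple $(i,l,z,\zeta)$, and let $Z$ be the $z$-th member of the family $\mathcal Z$ belonging to $\sigma^{il}$. Reserve $\Lambda\zeta/\eta'$ keys for this tuple, where $\Lambda$ is chosen below.

Fix $x_3$. For each $j$ and $\lambda$, take the maximal cubes among those at which $Z$ is present and
\[
\av{Z}_Q\le\zeta\,,\qquad\av{Z\tau^{lj}}_Q>\lambda/2\,.
\]
At each such cube, give $\lambda/\eta'$ keys to $\psi_j$. Choose them among the reserved keys that have not been used at this cube or above, as long as there are enough. If $\kappa$ is given to $\psi_j$ at $Q$, put a copy of $\psi_j$ attached to $Q$ into $\cH_\kappa$. Each $\cH_\kappa$ then has height at most $1$.

Give these cubes the weights $\lambda$. We claim that the weights are $CMb\zeta\log(1/\eta')$-Carleson. Those cubes that lie in a given $Q_0$ lie in the maximal subcubes $Q_1\subset Q_0$ at which $Z$ is present and $\av{Z}_{Q_1}\le\zeta$. For fixed $j$ and $\lambda$ they are disjoint. So their contribution to $Q_1$ is at most
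\[
2\,\EE\big(Z(x_2)\,\tau^{lj}(x_3,\{x\})(x_2)\mid x_3,\ x\in Q_1\big)\,.
\]
Summing over $j$ with \eqref{counts}, and then over $\lambda$, proves the claim.

The number of tuples is $N_1\le R^2e^{B_1}\log_2(2/\eta')$. Take
\[
\Lambda=CMb\log(1/\eta')\log(N_1/\e)\,.
\]
By \eqref{JN}, with error $\e$, no tuple runs out of keys.

\smallskip
\noindent{\bf Step 4: the variable $x_1$ draws the keys.} Fix $x_1$. Let $a$ be a member of the family $\mathcal A$ belonging to $\sigma^{il}$, and let $Z_a$ have the number $z$. For each $\zeta$, take the maximal cubes $Q\subset Q_a$ with $\av{Z_a}_Q>\zeta/2$. For each such cube and each key $\kappa$ reserved for $(i,l,z,\zeta)$, issue a ticket of weight $d_a\eta'/\e$.

If this ticket is drawn, put a copy of $u_i$, attached to $Q$ and with key $\kappa$, into a $\{1\}$-family $\mathcal U$. For the owner $(x_1,x_3)$, the ticket carries $(i,l,j)$ at those subcubes of $Q$ at or above which $\kappa$ has been given to $\psi_j$. By \eqref{rect1} and \eqref{counts}, the expected mass of $\mathcal U$ is at most
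\[
C\e^{-1}\Lambda\log(1/\eta')\sum_{i,l}\EE\sum_{a\text{ on }x}d_aZ_a(x_2)\le C\e^{-1}\Lambda\log(1/\eta')B_1M\,.
\]
There are at most $N_1\Lambda/\eta'$ keys. None of these bounds involves $C_2$. So, if $C_2$ is large, $\mathcal U$ and the $\cH_\kappa$ form a keyed dictionary with probability at least $1-\e$. This dictionary is independent of $\tilde f_2$. By Lemma \ref{unif}, a drawn ticket carries a bad triple with probability $O(\e)$.

Finally we verify \eqref{dom}. Consider a cube $Q$ at which \eqref{rect2} holds, and at and above which no tuple has run out of keys. Let $a$ be present with $\av{Z_a\tau^{lj}}_Q>\eta'$. Choose $\zeta$ and $\lambda$ with
\[
\zeta/2<\av{Z_a}_Q\le\zeta\,,\qquad\lambda/2<\av{Z_a\tau^{lj}}_Q\le\lambda\,.
\]
Then at least $\lambda/\eta'$ keys of $(i,l,z,\zeta)$ have been given to $\psi_j$. For each of them, $a$ has a ticket that carries $(i,l,j)$ at $Q$. These tickets have total weight at least $d_a\av{Z_a\tau^{lj}}_Q/\e$. The remaining members $a$ contribute at most $2\eta'e^{B_1}\le2\eta$ to \eqref{rect2}. Hence
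\[
\mu_Q(i,l,j)\le3\eta+\e W_Q(i,l,j)=\e\big(N^{-1}+W_Q(i,l,j)\big)
\]
with error $C\e$. Lemma \ref{tickets} now gives \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{fin}: the trilinear case}\label{sec-tri}

Let $\exp_k$ be the $k$-fold iterated exponential. A quantity is {\it tame} in $t\ge2$ if it is at most $\exp_k(t)$, where $k$ depends at most on $H$.

A {\it product dictionary} for $\{i,j\}$ consists of all tests $g\cdot h$, where $g$ ranges over an $\{i\}$-family and $h$ over a $\{j\}$-family. Its {\it size} is the sum of the masses of these two families. A {\it selection} from an $S$-family is a choice of a present member for each $(x_S,Q,J)$.

\subsection{Reduction to a small dictionary}

\begin{proposition}\label{small}
Let $\cF_3$ be an $(R,M)$-sparse $\{1,2\}$-family, and let $\cF_2$ be a scalar $\{1,3\}$-family of height at most $M$. There is a random product dictionary $\cD$ for $\{2,3\}$, of size at most $(\log R)^\Gamma$ with $\Gamma$ tame in $M/\e$, that has the following property.

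Let $f_1$ be a selection from a scalar $\{2,3\}$-family of height at most $M$. Suppose that $|\av{f_1t}_J|\le\lambda$ for $t\in\cD$, with error $\delta$. Then
\[
|\av{f_1f_2f_3}_J|\le\lambda+3\e\qquad(f_2\in\cF_2,\ f_3\in\cF_3)
\]
holds with error $C(\e+\delta)$.
\end{proposition}

\begin{proof}
None of the constructions below depends on $f_1$. By Proposition \ref{keyed}, we may replace $f_2$ by its approximant $f_2'$. The $f_2'$ form a sparse $\{1,3\}$-family. So we can apply Proposition \ref{keyed} again, with the indices $2$ and $3$ exchanged, and replace $f_3$ by an approximant $f_3'$. The two replacements cost $2\e$, with error $2\e$.

By \eqref{tensor}, and after taking a tensor product,
\[
f_2'f_3'=p\big((u_k\cdot\psi_k)_k\big)\,p'\big((u_k'\cdot\psi_k')_k\big)=A\,\Theta(\mathbf u)\cdot\Xi(\boldsymbol\psi,\boldsymbol\psi')\,.
\]
Here $\mathbf u$ is the tuple of all $u_k$ and $u_k'$, which are owned by $x_1$. The $\psi_k\in\cH_{\kappa(u_k)}$ are owned by $x_3$, and the $\psi_k'\in\cH'_{\kappa(u_k')}$ by $x_2$. The number $A$ and the length $n$ of $\mathbf u$ are tame. All these families have height at most $B$, and all keys are at most $e^B$. Here and below, $B$ and $b$ are bounded by tame powers of $\log R$.

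Let $\mathsf K$ be the convex hull of the range of $\Theta$. It is compact. Apply Theorem \ref{bil}, with $\e/A$ in place of $\e$, to the $\{1\}$-family $\{\Theta(\mathbf u)\}$ against the $\{2,3\}$-family $\{f_1\Xi(\boldsymbol\psi,\boldsymbol\psi')\}$. Both have height at most $M(Be^B)^n$. We obtain a labelling over $\emptyset$, of complexity $b$. At a cost of $\e$, with error $\e$, we may replace $\Theta(\mathbf u)$ by its label $\theta$.

Each label takes values in $\mathsf K$. So we can write it as a finite convex combination $\theta(y)=\sum_\beta\pi_\beta(y)\Theta(\mathbf w^\beta(y))$, where $\mathbf w^\beta=(w^\beta_k,w'^\beta_k)_k$ is a tuple of vectors in the unit ball. Then
\[
A\,\theta\cdot\Xi(\boldsymbol\psi,\boldsymbol\psi')=\sum_\beta\pi_\beta\,p\big((w_k^\beta\cdot\psi_k)_k\big)\,p'\big((w_k'^\beta\cdot\psi_k')_k\big)=g\cdot h\,,
\]
where
\[
g=\Big(\sqrt{\pi_\beta}\;p'\big((w_k'^\beta\cdot\psi_k')_k\big)\Big)_\beta\,,\qquad h=\Big(\sqrt{\pi_\beta}\;p\big((w_k^\beta\cdot\psi_k)_k\big)\Big)_\beta\,.
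\]
By \eqref{bern}, both $g$ and $h$ take values in the unit ball. In particular, the large factor $A$ has disappeared.

For a label $\theta$ and a tuple of keys $\boldsymbol\kappa$, the possible $g$ form a $\{2\}$-family and the possible $h$ form a $\{3\}$-family. Both have height at most $B^n$. Call these two families the bundle of $(\theta,\boldsymbol\kappa)$.

Let $x$ request $(\theta,\boldsymbol\kappa)$ at $Q$ if $\theta$ has been the label, at $Q$ or above, of some $\Theta(\mathbf u)$ with keys $\boldsymbol\kappa$. This depends only on $x_1$ and $Q$. There are at most $e^{b+nB}$ possible requests, and each $x$ makes at most $bB^n$ of them. Call $(\theta,\boldsymbol\kappa)$ bad for $(x_2,x_3)$ at $Q$ if $|\av{f_1\,g\cdot h}_J|>\lambda$ for some window $J$ and some present $g,h$ of its bundle.

Apply Corollary \ref{sample} with $S=\{2,3\}$, $P=\emptyset$ and parameter $\e$. Let $\cD$ be generated by the bundles of the sampled pairs $(\theta,\boldsymbol\kappa)$, each restricted to the cube at which it was sampled. Its size is at most a tame power of $\log R$. The corollary shows that a bad pair is requested with probability at most $C\e+2\delta$, and the proposition follows.
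\end{proof}

\subsection{Iteration}

Regard each $F_i$ as a family with one member for each owner, attached to $X$. Put
\[
\e_j=2^{-j}\e\,,\qquad\Gamma_j=\exp_k(1/\e_j)\,,\qquad R_j=\exp(\Gamma_j^3)\,,
\]
where $k$ is a large constant.

For each $i$ and $j$, independently, apply matching pursuit to $F_i$ with threshold $\e_j$. Use the dictionary of Lemma \ref{unif}, with $q=\e_j^{-3}$, for the class of product dictionaries of size at most $R_j$. Let $F_i^j$ be the polynomial approximants, with $s_j=C\e_j^{-2}\log(1/\e_j)$ and $h=C\e_j^{-4}R_j$. Put $E_i^j=F_i-F_i^j$.

By \eqref{sp}, $F_i^j$ is a selection from an $(R_j',M_j)$-sparse family, where $M_j=2^{s_j^3}$ and $R_j'=\exp(\Gamma_j^5)$. By Lemma \ref{unif} and \eqref{bern}, for every fixed product dictionary $\cD$ of size at most $R_j$,
\begin{equation}\label{Ej}
|\av{E_i^j\,t}_J|\le3\e_j\quad(t\in\cD)\quad\text{with error }C\e_j\,.
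\end{equation}

The numbers $M_j$ are tame in $1/\e_j$. Choose $k$ so large that $\Gamma_j$ exceeds $M_{j+1}$ and the exponent $\Gamma$ of Proposition \ref{small} for the parameters $M_{j+1}$ and $\e_j$. Since $\log\Gamma_{j+1}\le\Gamma_j$, we have
\begin{equation}\label{contract}
(\log R_{j+1}')^{\Gamma_j}=\exp(5\Gamma_j\log\Gamma_{j+1})\le R_j\,.
\end{equation}

Now telescope:
\[
E_1^jE_2^jE_3^j-E_1^{j+1}E_2^{j+1}E_3^{j+1}=\sum_{i=1}^3\big(F_i^{j+1}-F_i^j\big)\prod_{l<i}E_l^{j+1}\prod_{l>i}E_l^j\,.
\]
Each term is a difference of two products with an $(R_{j+1}',M_{j+1})$-sparse factor. Each of the other two factors is a residual of level $j$ or $j+1$, independent of the remaining factors. Divide these two by $2$, and let one of them play the role of $f_1$ in Proposition \ref{small}. By \eqref{Ej} and \eqref{contract}, the average of the term over $J$ is $O(\e_j)$, with error $C\e_j$.

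For the last term of the telescoping sum, fix $x_1$. Then $\frac14E_2^nE_3^n$ is the product of a member owned by $x_3$ and a member owned by $x_2$. Letting $x_1$ vary, we obtain a product dictionary of size at most $2^{L+1}M_n$. For large $n$ this is at most $R_n$. So \eqref{Ej} gives $|\av{E_1^nE_2^nE_3^n}_J|\le C\e_n$, with error $C\e_n$. Summing over $j<n$, we conclude that
\begin{equation}\label{E0}
|\av{E_1^0E_2^0E_3^0}_J|\le C\e\quad\text{with error }C\e\,.
\end{equation}

\subsection{Counting the scales}

In this subsection, ``bounded'' means bounded in terms of $\e$ and $H$. We have
\[
F_1F_2F_3-E_1^0E_2^0E_3^0=F_1^0F_2F_3+E_1^0F_2^0F_3+E_1^0E_2^0F_3^0\,.
\]
Up to a factor of at most $4$ and a permutation of the indices, each term on the right is a product $f_1f_2f_3$ of selections from families of bounded height. Here $f_3=A\,u\cdot v$ belongs to a sparse family with bounded parameters.

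Apply Theorem \ref{bil}, with $\e/M_0$ in place of $\e$, to $\{f_1v\}$ against $\{f_2u\}$. If $\psi$ is the label of $f_1v$ and $\phi=f_2\,u\cdot\psi$, then
\begin{equation}\label{phi}
|\av{f_1f_2f_3}_J-A\av{\phi}_J|\le\e\quad\text{with error }\e\,.
\end{equation}
The functions $\phi$ belong to a $\{1,3\}$-family of bounded height. Fix all random choices so that \eqref{E0} and \eqref{phi} hold, and the approximants and labels just used come from the true states, for all $x$ outside a set of probability $C\e$.

For each $\phi$ define stopping intervals. The first ones are the windows of $Q_\phi$. The successors of a stopping interval $J$ are the maximal dyadic $J'\subset J$ with $|\av{\phi}_{J'}-\av{\phi}_J|>\e/M_0$. By orthogonality of martingale differences, the stopping intervals have total length at most a bounded multiple of the side of $Q_\phi$.

The matching pursuits that produce the $F_i^0$ and the labels $\psi$ have pairs as owners, so their nodes are intervals. Call an interval {\it marked} for a pair if it is the node of a step in one of these procedures, or a stopping interval of some $\phi$, with that pair as owner. On average over the pair, the marked intervals have total length at most a bounded multiple of $2^L$.

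Let $\mathcal K(x)$ be the set of $k\in\{0,\dots,L\}$ with the following property: $x_1+x_2+x_3$ is within $(H+5)2^k$ of an endpoint of an interval of length at least $2^k$ that is marked for one of the three pairs of $x$. Given the pair, the third coordinate is uniformly distributed. So an interval $J$ contributes $O(|J|2^{-L})$ to the expected size of $\mathcal K(x)$. This expectation is therefore bounded, and $\mathcal K(x)$ has bounded size outside a set of probability $\e$.

Suppose that $x$ is not exceptional and that $[k,k']\cap\mathcal K(x)=\emptyset$. The windows of $Q_j(x)$ lie within $(H+4)2^j$ of $x_1+x_2+x_3$. Hence a marked interval of length less than $2^{k'}$ contains none of the windows of the cubes $Q_j(x)$, $k\le j\le k'$. Any other marked interval contains all of them or none.

It follows that, in each of the three terms, all these sites have the same members $f_1,f_2,f_3$, the same label $\psi$, and the same smallest stopping interval of $\phi$. So the numbers $A\av{\phi}_J$ differ by at most $2\e$. By \eqref{E0} and \eqref{phi},
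\[
|A_J(x)-A_{J'}(x)|\le C\e
\]
for any two of these windows. Replacing $\e$ by $\e/C$ proves Theorem \ref{fin}. \qed

\end{document}
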